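\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,latexsym,theorem}
\theoremstyle{plain}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\fin}{\hfill $\Box$ \par\medskip}
\title{\bf Infinitely Many Siegel Disks on Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a rational surface automorphism of positive entropy with infinitely many periodic Siegel disks, and hence with infinitely many Fatou components. The surface has Picard number $11$, the smallest value that positive entropy allows. We also show that the number of Siegel disks centered at fixed points can be prescribed while the total number remains infinite, and that a quadratic H\'enon map can have infinitely many Siegel disks.
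\end{abstract}

\section{Introduction} \label{sec:intro}
A periodic point of a surface automorphism is the center of a Siegel disk if the return map near it is analytically conjugate to an irrational rotation (see Section \ref{sec:pre}). The first rational surface automorphisms of positive entropy with Siegel disks are due to McMullen \cite{M} and Bedford-Kim \cite{BK1,BK3}, and Oguiso-Perroni \cite{OP} obtained arbitrarily many in higher dimensions. Uehara \cite{U} then proved that every $k\ge 0$ occurs as the number of fixed points at which Siegel disks are centered, on a rational surface depending on $k$. For rotation domains on K3 surfaces we refer to Iwasaki \cite{I} and Cao \cite{C}. Each of these constructions exhibits finitely many domains for a given map. Our first result is that infinitely many can coexist, and that this happens as soon as positive entropy is possible.

\begin{theorem} \label{thm:main1}
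There is an automorphism $F:X\to X$ of a rational surface of Picard number $11$ which has Siegel disks centered at periodic points of infinitely many different periods. In particular, $F$ has infinitely many periodic Fatou components. Its entropy is $\log\lambda$, where $\lambda\approx1.7221$ is the largest real root of $t^4-t^3-t^2-t+1$.

Moreover, an automorphism of positive entropy with infinitely many Siegel disks exists on some rational surface of Picard number $\rho$ if and only if $\rho\ge 11$.
\end{theorem}

Thus the iterates of $F$ have arbitrarily many fixed Siegel disks, in distinct Fatou components, on one surface. Since an automorphism has only finitely many isolated fixed points, the periods in Theorem \ref{thm:main1} are necessarily unbounded. The number of fixed centers can be prescribed at the same time, which strengthens the main theorem of \cite{U} for every $k$.

\begin{theorem} \label{thm:main2}
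For every integer $k\ge0$, some rational surface of Picard number at most $6k+11$ carries an automorphism of positive entropy, without periodic $(-1)$-curves, whose Siegel disks are centered at exactly $k$ fixed points and at periodic points of infinitely many different periods.
\end{theorem}

The method also applies to polynomial automorphisms. Ushiki \cite{Us} found a real two-parameter family of H\'enon maps in which the number of coexisting cycles of Siegel disks is unbounded on every open set of parameters. We obtain infinitely many for a single map, with prescribed Jacobian.

\begin{theorem} \label{thm:main3}
Let $\omega$ be an algebraic number of modulus $1$ that is not a root of unity. For a dense set of $s\in(-2,2)$, the H\'enon map $(x,y)\mapsto(y,\ \omega(y^2+sy)-\omega^2x)$ has Siegel disks centered at periodic points of infinitely many different periods.
\end{theorem}

We do not decide whether the total number of Siegel disks of a rational surface automorphism of positive entropy can be finite and nonzero. Nor does our method apply to rigid automorphisms, such as those of minimal entropy in \cite{M}.

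The proofs have three ingredients. The first is a continuous family of automorphisms multiplying a meromorphic $2$-form by a constant $\delta$ with $|\delta|=1$ that is not a root of unity. The continuous families of Bedford-Kim \cite{BK2} have $\delta=1$, which rules out Siegel disks away from the poles of the form. Our surfaces are modeled on those of the sixth Painlev\'e equation (see \cite{S}), with more points blown up, and the parameters are cross ratios.

The second is an antiholomorphic involution reversing the dynamics. When a multiplier of a symmetric cycle passes through a root of unity, a new cycle is born, and the symmetry keeps its multipliers on the unit circle. This use of reversibility to produce many Siegel disks goes back to Ushiki \cite{Us}.

The third is needed to pass to infinitely many cycles. We have no lower bound for the length of the parameter interval on which the new cycle is elliptic, so this interval might miss the Cantor set of parameters at which the old cycles have a uniform small divisor estimate. We prove that there are parameters of birth which are density points of that Cantor set. The proof combines linear forms in logarithms with a determinant argument in the spirit of Bombieri-Pila \cite{BP} and Habegger \cite{H}.

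Section \ref{sec:pre} collects preliminaries and states a criterion for infinitely many Siegel disks. The automorphisms are constructed in Section \ref{sec:maps}, and Theorems \ref{thm:main1} and \ref{thm:main2} are proved in Section \ref{sec:two}. Sections \ref{sec:pp1} and \ref{sec:pp2} contain the proofs of the criterion and of the arithmetic proposition behind it.

\section{Preliminary} \label{sec:pre}
We write $\e(\theta)=\exp(2\pi i\theta)$, and $\|\theta\|$ for the distance from $\theta\in\R$ to $\Z$. The {\it multipliers} of a periodic point $w$ of a map $F$, of exact period $n$, are the eigenvalues $(\mu,\nu)$ of $DF^n(w)$.

\begin{definition}
The point $w$ is a {\it Siegel center} if $|\mu|=|\nu|=1$, $\mu^i\nu^j\ne1$ for all $(i,j)\in\Z^2\setminus\{(0,0)\}$, and $F^n$ is analytically conjugate near $w$ to $(x,y)\mapsto(\mu x,\nu y)$. A neighborhood of $w$ corresponding to a bidisk is a {\it Siegel disk} centered at $w$.
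\end{definition}

The {\it Fatou components} of an automorphism $F$ are the connected components of the largest open set on which $\{F^n\}_{n\ge0}$ is normal.

\begin{lemma} \label{lem:fatou}
Siegel centers in the same Fatou component have the same period.
\end{lemma}
\pf Let $w,w'$ be Siegel centers of periods $n,n'$ in a component $U$, and let $(\mu,\nu)$ be the multipliers of $w$. By Kronecker's theorem there are integers $j_l\to\infty$ with $j_l\equiv1 \pmod{n'}$ and $(\mu^{j_l},\nu^{j_l})\to(1,1)$. Then $F^{nj_l}$ tends to the identity near $w$, and hence on $U$ by normality. As $F^{nj_l}(w')=F^n(w')$, the period $n'$ divides $n$. By symmetry $n=n'$. \fin

We use three classical theorems, in the following special cases.

\begin{theorem}[Brjuno \cite{B}] \label{thm:B}
A periodic point is a Siegel center if its multipliers have modulus $1$ and there are $c,C>0$ such that $|\mu^i\nu^j-1|\ge c\exp(-C\sqrt{|i|+|j|})$ for all $(i,j)\neq(0,0)$.
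\end{theorem}

\begin{theorem}[Baker-W\"ustholz \cite{BW}] \label{thm:BW}
For each $H>0$ there is $C>0$ with the following property. Let $\theta,\alpha\in\R$, and assume that $\e(\theta),\e(\alpha)$ have absolute logarithmic height at most $H$ and lie in a number field of degree at most $d$. Then for $a,b\in\Z$, the number $\|a\theta+b\alpha\|$ is either zero or at least $(2+|a|+|b|)^{-Cd^6}$.
\end{theorem}
This is the main theorem of \cite{BW} for logarithms of $\e(\theta)$, $\e(\alpha)$ and $-1$, where the constant is $O(d^5\log 2d)$.

\begin{theorem}[Liardet \cite{L}] \label{thm:L}
Let $\Gamma\subset(\C^*)^2$ be a finitely generated subgroup. If an irreducible curve in $(\C^*)^2$ contains infinitely many points having a positive power in $\Gamma$, then it has an equation of the form $z_1^mz_2^n=c$.
\end{theorem}

Throughout, $\delta=\e(\alpha)$ denotes an algebraic number of modulus $1$ that is not a root of unity. By Theorem \ref{thm:BW} there are $c,\kappa>0$ such that
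\begin{equation} \label{eqn:alpha}
\|b\alpha\|\ge c|b|^{-\kappa}\qquad(b\in\Z\setminus\{0\}).
\end{equation}
For $0<\gamma\le1$, let $\cD(\gamma)$ be the set of $\theta\in\R$ satisfying
\begin{equation} \label{eqn:D}
\|a\theta+b\alpha\|>\gamma\exp\bigl(-\sqrt{|a|+|b|}\bigr)\qquad\text{for all } a,b\in\Z,\ a\ne0 .
\end{equation}
Its complement has measure $O(\gamma)$ in any bounded interval.

\begin{lemma} \label{lem:siegel}
If $\theta\in\overline{\cD(\gamma)}$ and $n\ge1$, then a periodic point with multipliers $\mu=\e(\theta)$ and $\nu=\delta^n/\mu$ is a Siegel center.
\end{lemma}
\pf We have $\mu^i\nu^j=\e((i-j)\theta+jn\alpha)$. Apply Theorem \ref{thm:B}, using the non-strict form of (\ref{eqn:D}) if $i\ne j$, and (\ref{eqn:alpha}) if $i=j$. \fin

Now let $f_s$ be a birational map of $\C^2$ with coefficients in $\Qb(s)$. Fix a Zariski open set $\Omega\subset\C\times\C^2$, defined over $\Qb$, on which $(s,w)\mapsto f_s(w)$ is regular and $Df_s(w)$ is invertible. By a periodic point of $f_s$ we always mean one whose orbit lies in the fiber of $\Omega$ over $s$.

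\begin{definition} \label{def:rev}
We call $(f_s)$ a {\it reversible family} if the following hold.
\begin{enumerate}
\item[(R1)] $\mathrm{Det}\,Df_s^n(w)=\delta^n$ at every periodic point $w$ of period $n$.
\item[(R2)] There is an antiholomorphic involution $\sigma$ of $\C^2$ with $f_{\bar s}\circ\sigma\circ f_s=\sigma$.
\item[(R3)] Every periodic point of period $n$ is an isolated fixed point of $f_s^{nq}$ for all $q\ge1$.
\item[(R4)] For each $s$ there is $M_s$ such that, for all $n$, the multipliers of the periodic points of period $n$ have modulus at most $M_s^n$.
\end{enumerate}
An {\it elliptic branch} of period $n$ over an open interval $I\subset\R$ is a pair $(w,\theta)$ of real analytic maps $w:I\to\C^2$ and $\theta:I\to\R$ such that $\theta'$ does not vanish, $\sigma(w(s))=w(s)$, and $w(s)$ is a periodic point of $f_s$ of exact period $n$ having $\e(\theta(s))$ as a multiplier.
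\end{definition}

Our criterion is the following. It is proved in Section \ref{sec:pp1}.

\begin{proposition} \label{prop:crit}
Let $(w_1,\theta_1),\dots,(w_k,\theta_k)$, $k\ge1$, be elliptic branches of a reversible family over an interval $I$. Then for a dense set of $s\in I$, the points $w_1(s),\dots,w_k(s)$ are Siegel centers, and $f_s$ has Siegel centers of infinitely many different periods.
\end{proposition}

\noindent{\it Proof of Theorem \ref{thm:main3}}.
The family satisfies (R1) and (R2) with $\delta=\omega^2$, $\Omega=\C\times\C^2$ and $\sigma(x,y)=(\bar y,\bar x)$. A H\'enon map has finitely many periodic points of each period, and all its periodic points lie in a bounded set \cite{FM}. This gives (R3) and (R4). The origin is a fixed point with multipliers $\omega\,\e(\pm\vartheta)$, where $2\cos2\pi\vartheta=s$. It is therefore an elliptic branch over $(-2,2)$, and Proposition \ref{prop:crit} applies. \fin

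\section{Birational Maps Preserving the Diagonal} \label{sec:maps}
Let $\varepsilon=\pm1$, and let $T\subset\PP^1$ be a finite set with $\varepsilon T=T$. Choose numbers $c_t\in\C$ for $t\in T$, possibly zero, with $\sum_tc_t=1+\delta$. We consider the birational map of $\PP^1\times\PP^1$ given by
\begin{equation} \label{eqn:f}
f(x,y)=(\varepsilon y,\varepsilon z),\qquad
\frac1{y-z}+\frac{\delta}{y-x}=R(y):=\sum_{t\in T\setminus\{\infty\}}\frac{c_t}{y-t}.
\end{equation}
The equation for $z$ says that the $1$-form on $\PP^1$ with simple poles of residues $1,\delta,-c_t$ at $z,x,t$ vanishes at $y$. It is thus invariant under M\"obius transformations, and the point $\infty$ needs no separate treatment in local computations. Differentiation gives
\[
\frac{dz-dy}{(y-z)^2}+\delta\,\frac{dx-dy}{(y-x)^2}=R'(y)\,dy .
\]
Hence $f^*\eta=\delta\eta$ for $\eta=dx\wedge dy/(x-y)^2$. Moreover, at a point where $z=x\neq y$ we have
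\begin{equation} \label{eqn:Df}
Df=\varepsilon\begin{pmatrix}0&1\\-\delta&A\end{pmatrix},\qquad A=1+\delta+(x-y)^2R'(y).
\end{equation}

Let $W$ be the blowup of $\PP^1\times\PP^1$ at the points $(t,t)$, $t\in T$, with exceptional curves $C_t$. Denote by $\Delta$, $V_t$, $H_t$ the strict transforms of $\{x=y\}$, $\{x=t\}$, $\{y=t\}$. The function $r=(x-t)/(x-y)$ restricts to a coordinate on $C_t$, independent of the choice of affine coordinate on $\PP^1$. The curves $V_t,H_t,\Delta$ meet $C_t$ at $r=0,1,\infty$ respectively. We identify $\bigcup_tC_t\setminus\Delta$ with $T\times\C$, and define a bijection of this set by
\[
\hat f(t,r)=\bigl(\varepsilon t,\ c_t+\delta(r-1)\bigr).
\]

\begin{proposition} \label{prop:lift}
Let $B\subset T\times(\C\setminus\{0,1\})$ be a finite set such that
\[
\hat f\bigl(B\cup(T\times\{1\})\bigr)=B\cup(T\times\{0\}).
\]
Let $X$ be the blowup of $W$ at $B$, let $E(t,r)$ be the exceptional curve over $(t,r)\in B$, and put $E(t,0)=V_t$, $E(t,1)=H_t$. Then $f$ lifts to an automorphism $F$ of $X$. It acts on $\Delta\cong\PP^1$ by $u\mapsto\varepsilon u$, maps $C_t$ to $C_{\varepsilon t}$ by $\hat f$, and maps $E(t,r)$ to $E(\hat f(t,r))$ for $r\neq0$.
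\end{proposition}
\pf Contracting the curves $V_t$ in $W$ gives a $\PP^1$-bundle $\mathbb F$ over the $x$-line, with fiber $C_t$ over $t$. The surface $X$ is the blowup of $\mathbb F$ at $B\cup(T\times\{0\})$. Write $f=\iota\circ\psi\circ\tau$, where $\tau(x,y)=(y,x)$, $\iota(x,y)=(\varepsilon x,\varepsilon y)$, and $\psi$ is given in the coordinates $x$ and $v=1/(x-y)$ by $\psi(x,v)=(x,R(x)-\delta v)$. Near $C_t$ the pair $(x,r)$, with $r=(x-t)v$, is a coordinate system on $\mathbb F$, in which
\[
\psi(x,r)=\bigl(x,\ (x-t)R(x)-\delta r\bigr).
\]
Hence $\psi$ is an automorphism of $\mathbb F$. It fixes $\Delta$ pointwise and acts on $C_t$ by $r\mapsto c_t-\delta r$. The map $\iota$ is also an automorphism of $\mathbb F$, and it sends $(t,r)$ to $(\varepsilon t,r)$.

The map $\tau$ is an automorphism of $W$ which fixes $\Delta$ pointwise, exchanges $H_t$ and $V_t$, and acts on $C_t$ by $r\mapsto1-r$. So it maps $X$ isomorphically onto the blowup of $W$ at $\tau(B)$, that is, onto the blowup of $\mathbb F$ at $\tau(B\cup(T\times\{1\}))$. Finally $\iota\circ\psi$ carries this last set to $\hat f(B\cup(T\times\{1\}))=B\cup(T\times\{0\})$. \fin

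We apply this in two cases. In both of them we put $Y=(1+\delta)^2/\delta$.
\begin{enumerate}
\item[(I)] Here $\varepsilon=1$ and $\delta$ is a nonreal root of $t^4-t^3-t^2-t+1$, so that $Y=(5-\sqrt{13})/2\approx0.697$ and $Y^2=5Y-3$. Let $P$ be a cubic polynomial with simple roots, and let $T$ consist of its roots and $\infty$. Put $c_t=\delta/(1+\delta)$ at the roots, and $c_\infty=(\delta+\delta^2)/(1+\delta+\delta^2)$. The condition $\sum c_t=1+\delta$ reads $3+Y/(Y-1)=Y$, which holds. We have $R=\frac{1+\delta}{Y}P'/P$.
\item[(II)] Here $\varepsilon=-1$, $N\ge1$, and $\delta$ is a nonreal root of $t^4-2Nt^3+t^2-2Nt+1$, so that $Y=N+2-\sqrt{N^2+1}\in(1,2)$. Let $P$ be a polynomial of degree $2N$ with simple roots such that $P(u)$ and $P(-u)$ are coprime, and let $T$ be the set of roots of $P(u)P(-u)$. For each root $t$ of $P$ put
\[
c_t=\frac{1+\delta}{2N}=\frac{\delta+\delta^2+\delta^3+\delta^4}{1+\delta^2+\delta^4},\qquad c_{-t}=0 .
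\]
We have $R=\frac{1+\delta}{2N}P'/P$.
\end{enumerate}
In each case $\delta+\delta^{-1}=Y-2$ is a quadratic irrational in $(-2,2)$ whose conjugate exceeds $2$. Thus $\delta$ has modulus $1$ and degree $4$, and it is conjugate to a Salem number $\lambda>1$. In particular it is not a root of unity.

If $c_t=0$, then $\hat f(t,1)=(\varepsilon t,0)$. Otherwise $c_t=(\delta+\dots+\delta^n)/S$, where $(n,S)$ is $(1,1+\delta)$, $(2,1+\delta+\delta^2)$ or $(4,1+\delta^2+\delta^4)$. The $r$-coordinates along the $\hat f$-orbit of $(t,1)$ are then, respectively,
\[
1\mapsto\frac{\delta}{S}\mapsto0,\qquad\qquad
1\mapsto\frac{\delta^2+\delta}{S}\mapsto\frac{\delta^2}{S}\mapsto0,
\]
\[
1\mapsto\frac{\delta^4+\delta^3+\delta^2+\delta}{S}\mapsto\frac{\delta^4+\delta^2-\delta}{S}\mapsto\frac{\delta^4+\delta^3}{S}\mapsto\frac{\delta^4-\delta^3-\delta}{S}\mapsto0 .
\]
For each intermediate value $r$, both $Sr$ and $S(r-1)$ are a power of $\delta$ times a nonzero integer polynomial in $\delta$ of degree at most $3$. Hence $r\ne0,1$. The intermediate points are distinct because $\hat f$ is injective, and they form a set $B$ as in Proposition \ref{prop:lift}. We obtain an automorphism $F:X\to X$, and for each $t$ with $c_t\ne0$ a chain of curves
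\begin{equation} \label{eqn:chain}
H_t=E_0\to E_1\to\dots\to E_n\to E_{n+1}=V_{\varepsilon t},
\end{equation}
where $E_1,\dots,E_n$ are exceptional and $E_j$ meets $C_{\varepsilon^jt}$. The Picard number $2+\#T+\#B$ equals $11$ in case (I) and $12N+2$ in case (II).

\begin{proposition} \label{prop:curves}
In cases (I) and (II), we have $h_{\mathrm{top}}(F)=\log\lambda$. The only irreducible periodic curves of $F$ are $\Delta$ and the $C_t$, and none of them is a $(-1)$-curve.
\end{proposition}
\pf Let $D_x,D_y\in\mathrm{Pic}(X)$ be the classes of the fibers of $x$ and $y$, and let $\mathcal E_t=C_t+\sum_{(t,r)\in B}E(t,r)$ be the total transform of $C_t$. Then
\[
F_*D_y=D_x,\qquad D_x=V_t+\mathcal E_t,\qquad D_y=H_t+\mathcal E_t,\qquad \Delta=D_x+D_y-\sum_t\mathcal E_t .
\]
The classes $D_x,D_y,C_t$ and $E(t,r)$, $(t,r)\in B$, form a basis of $\mathrm{Pic}(X)$. Define a linear form $\ell$ by $\ell(D_y)=1$, $\ell(D_x)=\delta$, $\ell(C_t)=0$, and $\ell(E_j)=\delta^j/S$ for $1\le j\le n$ on each chain (\ref{eqn:chain}). Then $\ell(\Delta)=1+\delta-\sum c_t=0$. In each of the three types of chain, $\ell(V_{\varepsilon t})=\delta-\ell(\mathcal E_{\varepsilon t})=\delta^{n+1}/S$. So $\ell\circ F_*=\delta\ell$ holds on the basis obtained by replacing $D_x$ with $\Delta$. Therefore $\delta$, and with it $\lambda$, is an eigenvalue of $F_*$. By the Hodge index theorem, $F_*$ has at most one eigenvalue of modulus greater than $1$. The theorems of Gromov and Yomdin give $h_{\mathrm{top}}(F)=\log\lambda$.

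Suppose there is another irreducible periodic curve, and let $Z$ be the sum of the curves in its orbit. Put $d=Z\cdot D_x=Z\cdot D_y\ge0$. Let $m_t-1$ be the number of points of $B$ on $C_t$. The $m_t-1$ corresponding exceptional curves, together with one of $H_t$ and $V_t$, belong to a single chain (\ref{eqn:chain}). They therefore have the same intersection number $e_t$ with $Z$. It follows that $d=m_te_t+Z\cdot C_t\ge m_te_t$ and $Z\cdot\mathcal E_t=d-e_t$, whence
\[
0\le Z\cdot\Delta\le d\Bigl\{2-\sum_{t\in T}\Bigl(1-\frac1{m_t}\Bigr)\Bigr\}.
\]
The sum equals $13/6$ in case (I) and $8N/3$ in case (II), so $d=0$. Then $Z$ consists of curves $E(t,r)$ with $(t,r)\in B$. But the orbit of such a curve contains some $V_{t'}$, and $V_{t'}\cdot D_y=1$. This is a contradiction. Finally, $\Delta^2=2-\#T\le-2$ and $C_t^2=-m_t\le-2$. \fin

\begin{proposition} \label{prop:family}
Let $P_s$ be a polynomial depending affinely on $s$, with real algebraic coefficients, which satisfies the requirements of (I), or those of (II), for all $s$ outside a finite set $\Sigma$. Then the corresponding maps $f_s$ form a reversible family, with $\sigma(x,y)=(\varepsilon\bar y,\varepsilon\bar x)$ and with $\Omega$ defined by $s\notin\Sigma$, $x\ne y$, $P_s(y)\ne0$ and $z\ne\infty$.
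\end{proposition}
\pf We take for $\Sigma$ the set where the requirements fail, which consists of algebraic numbers. On the fibers of $\Omega$ the map $f_s$ is identified with the automorphism $F_s$, and $\eta$ has no zeros or poles. So (R1) follows from $f_s^*\eta=\delta\eta$, (R3) from Proposition \ref{prop:curves}, and (R4) from the compactness of the surface. Since $R_s$ is a real multiple of $(1+\delta)P_s'/P_s$, the complex conjugate of $R_s(y)$ is $\delta^{-1}R_{\bar s}(\bar y)$. Conjugating (\ref{eqn:f}) thus gives
\[
\frac1{\bar y-\bar x}+\frac{\delta}{\bar y-\bar z}=R_{\bar s}(\bar y).
\]
This means that $f_{\bar s}$ sends $\sigma(f_s(x,y))=(\bar z,\bar y)$ to $(\varepsilon\bar y,\varepsilon\bar x)=\sigma(x,y)$, which is (R2). \fin

\section{Automorphisms with Infinitely Many Siegel Disks} \label{sec:two}
By Propositions \ref{prop:crit} and \ref{prop:family}, it remains to find elliptic branches. We begin with case (I), and take
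\[
P_s(u)=u^2+1-\frac4Y+s\Bigl(u^3+\frac{6-Y}{2-Y}\,u\Bigr).
\]
The coefficient of $s$ is a cubic with simple roots, so the same is true of $P_s$ for all but finitely many $s$.

\begin{lemma} \label{lem:two}
For this family, $(-i,i)$ is an elliptic branch of period $2$ over some interval.
\end{lemma}
\pf The coefficients are chosen so that $2yP_s'(y)=YP_s(y)$ at $y=\pm i$, and for real $s$ we have $P_s(\pm i)=-4/Y\pm4is/(2-Y)\ne0$. Hence $R_s(y)=(1+\delta)/(2y)$ at $y=\pm i$, and $f_s$ exchanges $(-i,i)$ and $(i,-i)$. Both points are fixed by $\sigma$. At $(\mp i,\pm i)$, the entry $A$ of (\ref{eqn:Df}) equals
\[
A_\pm=(1+\delta)\Bigl(1-Y-\frac4Y\frac{P_s''(\pm i)}{P_s(\pm i)}\Bigr)
=(1+\delta)\Bigl(1-Y+\frac{(2-Y)(2\pm6is)}{2-Y\mp iYs}\Bigr).
\]
The trace of $Df_s^2$ is $A_+A_--2\delta$, and its determinant is $\delta^2$. So for real $s$ the multipliers are $\delta\,\e(\pm\vartheta)$, where
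\[
2\cos2\pi\vartheta=\chi(s):=Y\Bigl|1-Y+\frac{(2-Y)(2+6is)}{2-Y-iYs}\Bigr|^2-2 .
\]
Now $\chi(0)=Y(3-Y)^2-2=Y+1$ lies in $(-2,2)$. The function $\chi$ is not constant, because the expression inside the absolute value tends to $1-Y-6(2-Y)/Y<-10$ as $s\to\infty$. Thus, for small $s>0$, we have $s\notin\Sigma$, $|\chi(s)|<2$ and $\chi'(s)\ne0$. \fin

\noindent{\it Proof of Theorem \ref{thm:main1}}.
Proposition \ref{prop:crit} and Lemma \ref{lem:two} give a parameter $s$ for which $F=F_s$ has Siegel centers of infinitely many different periods. The surface has Picard number $11$, and the entropy is given by Proposition \ref{prop:curves}. The assertion about Fatou components follows from Lemma \ref{lem:fatou}. Since $F$ fixes $\Delta$ pointwise, blowing up points of $\Delta$ gives examples for every $\rho>11$. Conversely, by a theorem of Nagata, a rational surface with an automorphism of positive entropy is a blowup of $\PP^2$ in at least ten points (see \cite{M}), so that $\rho\ge11$. \fin

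\begin{lemma} \label{lem:nofix}
In case (I), no fixed point of $F$ is a Siegel center.
\end{lemma}
\pf As $x\circ F=y$, a fixed point lies on $\Delta$, on some $C_t$, or on some $E(t,r)$ with $(t,r)\in B$. On $\Delta$ one multiplier is $1$. The curve $E(t,r)$ is disjoint from its image, since they are distinct exceptional curves of $X\to\mathbb F$. On $C_t\setminus\Delta$ the only fixed point is the fixed point $r_*$ of $\hat f$, and the multiplier along $C_t$ is $\delta$. From $y-t=(1-1/r)(x-t)$ we see that the other multiplier is $1-1/r_*$. The relation $\hat f^{\,n+1}(t,1)=(t,0)$ reads $\delta^{n+1}(1-r_*)=-r_*$, so $1-1/r_*=\delta^{-n-1}$. The multipliers are therefore multiplicatively dependent. \fin

We turn to case (II). For a small rational number $\epsilon>0$, put
\[
L(u)=\prod_{j=1}^N\bigl(u+u^{-1}-2-j\epsilon\bigr),\qquad P_s(u)=u^N\bigl(L(u)+s\bigr).
\]
The function $L$ has exactly $2N$ critical points in $\C^*$, all simple. One of them is $-1$. The other $2N-1$ are positive and tend to $1$ as $\epsilon\to0$. A multiple root of $P_s$ is a critical point of $L$, and a common root of $P_s(u)$ and $P_s(-u)$ is a zero of $L(u)-L(-u)\not\equiv0$. So $P_s$ satisfies the requirements of (II) for all but finitely many $s$.

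\begin{lemma} \label{lem:fix}
For $s\notin\Sigma$, the fixed points of $F_s$ are two points of $\Delta$, which are not Siegel centers, and the $2N$ points $(-y,y)$ with $L'(y)=0$. At the latter points
\[
\frac{\{\mathrm{Tr}\,Df_s\}^2}{\mathrm{Det}\,Df_s}=Y\bigl(1-\beta_y(s)\bigr)^2,\qquad \beta_y(s):=\frac{2y^2L''(y)}{N(L(y)+s)} .
\]
\end{lemma}
\pf A fixed point satisfies $x=-y$. If $y\in\{0,\infty\}$, then $y\notin T$ and the point lies on $\Delta$, where one multiplier is $-1$. Otherwise it lies off the diagonal. In that case $P_s(y)\neq0$, because $F_s(H_t)$ lies over the diagonal when $P_s(t)=0$. So the point is fixed exactly when $z=x$ in (\ref{eqn:f}), that is, when $R_s(y)=(1+\delta)/(2y)$. Since
\[
R_s(y)=(1+\delta)\Bigl(\frac1{2y}+\frac{L'(y)}{2N(L(y)+s)}\Bigr),
\]
this is equivalent to $L'(y)=0$. Now (\ref{eqn:Df}) gives $\mathrm{Tr}\,Df_s=(1+\delta)(1-\beta_y(s))$. \fin

\noindent{\it Proof of Theorem \ref{thm:main2}}.
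For $k=0$ we use the automorphism of Theorem \ref{thm:main1} and Lemma \ref{lem:nofix}. For $k\ge1$ we use the family above with $N=\lceil k/2\rceil$, whose Picard number is $12N+2\le6k+8$. The points $(-y,y)$ in Lemma \ref{lem:fix} are fixed by $\sigma$, and $\beta_y$ is real for real $s$, with nonvanishing derivative. So $(-y,y)$ is an elliptic branch over any interval, disjoint from $\Sigma$, on which $Y(1-\beta_y)^2<4$. Where $Y(1-\beta_y)^2>4$, its multipliers do not have modulus $1$. Recall that $1<Y<2$.

If $k=2N$, let $I$ be an interval of large values of $s$. Then every $\beta_y$ is small, and all $2N$ points are elliptic branches.

If $k=2N-1$, let $s_1=-L(-1)$. As $\epsilon\to0$, the function $L$ tends to $(u-1)^{2N}/u^N$. Hence, for each positive critical point $y$, the number $\beta_y(s_1)$ tends to $0$ if $N\ge2$, and to $1$ if $N=1$. On the other hand $\beta_{-1}$ has a pole at $s_1$. Fix $\epsilon$ small, and let $I$ be an interval sufficiently close to $s_1$ and disjoint from $\Sigma$. Then the $2N-1$ points with $y>0$ are elliptic branches over $I$, and the point with $y=-1$ is not a Siegel center for any $s\in I$.

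In both cases Proposition \ref{prop:crit} gives $s\in I$ for which exactly $k$ fixed points are Siegel centers and there are Siegel centers of infinitely many different periods. The remaining assertions follow from Proposition \ref{prop:curves}. \fin

\section{Proof of Proposition \ref{prop:crit}} \label{sec:pp1}
Let $(f_s)$ be a reversible family. We need three lemmas on elliptic branches and one arithmetic proposition.

\begin{lemma} \label{lem:alg}
For an elliptic branch $(w,\theta)$, the function $\mu(s)=\e(\theta(s))$ is algebraic over $\Qb(s)$. In particular, the multipliers of two branches over the same interval are algebraically dependent over $\Qb$.
\end{lemma}
\pf For each $s$, the point $w(s)$ is by (R3) an isolated solution of equations defined over the field generated by $\Qb$ and $s$. If $s$ is transcendental, $(s,\mu(s))$ is therefore a zero of a nonzero polynomial over $\Qb$. There are countably many such polynomials, so one of them vanishes for uncountably many $s$, and hence identically. \fin

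\begin{lemma} \label{lem:bif}
Let $(w,\theta)$ be an elliptic branch of period $n$, and let $\theta(s_0)=p/q$ in lowest terms, with $q\ge2$. Then there is an elliptic branch $(\hat w,\hat\theta)$ of period $nq$ over an open interval with endpoint $s_0$, such that
\begin{equation} \label{eqn:slope}
\lim_{s\to s_0}\frac{\hat\theta(s)}{\theta(s)-p/q}=-mq^2\qquad\text{for some integer } m\ge1 .
\end{equation}
\end{lemma}
\pf Extend $w$ and $\theta$ holomorphically near $s_0$, so that $\sigma(w(s))=w(\bar s)$. We use $\xi=\theta(s)$ as the parameter and put $g_\xi=f_s^n$. The multipliers $\e(\xi)$ and $\delta^n\e(-\xi)$ are distinct for $\xi$ near $p/q$, because $\delta$ is not a root of unity. Choose affine coordinates $(u,v)$ centered at $w(s)$, depending holomorphically on $\xi$, in which $Dg_\xi(0)$ is diagonal with these entries. Write $g_\xi^q=(\varphi_1,\varphi_2)$.

At the base point $(\xi,u,v)=(p/q,0,0)$ we have $\partial_v\varphi_2=\delta^{nq}\ne1$. So the equation $\varphi_2=v$ has a unique local solution $v=V(\xi,u)$, and $V(\xi,0)=0$. We can then write
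\[
\varphi_1(\xi,u,V(\xi,u))-u=u\,G(\xi,u),\qquad G(\xi,0)=\e(q\xi)-1 .
\]
Since $\partial_\xi G(p/q,0)=2\pi iq$, the equation $G=0$ defines a holomorphic function $\xi=\Xi(u)$. Thus, near the base point, the fixed points of the maps $g_\xi^q$ form two smooth curves: $\{u=v=0\}$, and a curve $\Gamma$ with coordinate $u$ on which $\xi=\Xi(u)$. By (R3), $\Xi$ is not constant.

The map $g$ preserves $\Gamma$ and acts on it by $u\mapsto\e(p/q)u+O(u^2)$, leaving $\Xi$ invariant. Hence $\Xi-p/q$ vanishes at $0$ to an order $mq$ with $m\ge1$. Moreover the points of $\Gamma$ with small $u\neq0$ have exact period $q$ under $g_\xi$. Being close to $w(s_0)$, they have exact period $nq$ under $f_s$.

By (R2), the map $(s,w')\mapsto(\bar s,\sigma(w'))$ induces an antiholomorphic involution of the germ $\Gamma$. Its fixed set is a real analytic arc through $u=0$. On this arc $\xi$ is real, and $\Xi'(u)\neq0$ for small $u\neq0$. So a small open half of the arc is the graph of a real analytic map $\hat w$ over an interval with endpoint $s_0$, and $\sigma(\hat w(s))=\hat w(s)$.

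Let $\hat\mu,\hat\nu$ be the eigenvalues of $Dg_\xi^q$ along $\Gamma$. They are holomorphic in $u$, with values $1$ and $\delta^{nq}\ne1$ at $u=0$. At a point of the arc, $\sigma$ conjugates $g_\xi^q$ to its inverse, so the set $\{\hat\mu,\hat\nu\}$ is invariant under $\zeta\mapsto1/\bar\zeta$. Since $1/\overline{\hat\mu}$ is close to $1$, it equals $\hat\mu$. Thus $\hat\mu=\e(\hat\theta)$ with $\hat\theta$ real and small. Finally, on $\Gamma$ we have
\[
(\hat\mu-1)(\hat\nu-1)=\mathrm{Det}(Dg_\xi^q-\mathrm{Id})=(\partial_v\varphi_2-1)\,\partial_u(uG)
=-(\partial_v\varphi_2-1)\,\partial_\xi G\cdot u\,\Xi'(u).
\]
As $u\to0$, both $\hat\nu-1$ and $\partial_v\varphi_2-1$ tend to $\delta^{nq}-1$, while $u\,\Xi'(u)\sim mq(\xi-p/q)$. Hence $\hat\mu-1\sim-2\pi i\,mq^2(\xi-p/q)$, which is (\ref{eqn:slope}). In particular $\hat\mu$ is not constant, so $\hat\theta'\ne0$ after shrinking the interval. \fin

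\begin{lemma} \label{lem:aff}
Let $(w,\theta)$ and $(\tilde w,\tilde\theta)$ be elliptic branches over an interval containing a compact interval $J$. If $q$ is large enough and $s_0\in J$, then the function $\hat\theta$ of Lemma \ref{lem:bif} is not an affine function of $\tilde\theta$.
\end{lemma}
\pf Let $\tilde\mu=\e(\tilde\theta)$, and let $\Psi(s,\tilde\mu)=0$ be its irreducible equation over $\Qb$. As $\tilde\mu$ is not constant, we can fix, independently of $q$, a point $(s_*,\mu_*)$ on the curve $\Psi=0$ such that $\mu_*$ is transcendental and $|\mu_*|>1$.

Suppose that $\hat\theta=\beta\tilde\theta+\mathrm{const}$. By (\ref{eqn:slope}),
\[
|\beta|\ge q^2\min_J|\theta'/\tilde\theta'| .
\]
The functions $\hat\mu=\e(\hat\theta)$ and $\tilde\mu$ are algebraically dependent by Lemma \ref{lem:alg}, so $\beta=b/a$ is rational. Then $\hat\mu^a=\zeta\tilde\mu^b$ for a constant $\zeta$ of modulus $1$, which is algebraic by the same lemma.

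Take a transcendental $s$ in the domain of $\hat w$. Both $(s,\tilde\mu(s))$ and $(s_*,\mu_*)$ are generic points of the curve $\Psi=0$ over $\Qb$. So some automorphism of the field $\C$, fixing $\Qb$ pointwise, sends the first to the second. It sends $\hat w(s)$ to a periodic point of $f_{s_*}$ of period $nq$, having a multiplier $\hat\mu_*$ with $\hat\mu_*^a=\zeta\mu_*^b$. By (R1), the two multipliers of this point have moduli $|\mu_*|^{\pm\beta}$. Then (R4) gives $|\mu_*|^{|\beta|}\le M_{s_*}^{nq}$, that is, $|\beta|=O(q)$. This is impossible for large $q$. \fin

Let $J\subset\R$ be a compact interval. A real analytic function $\phi$ on a neighborhood of $J$ is called {\it admissible} if $\phi'$ does not vanish on $J$, $\phi$ is not affine, and $\e(\xi)$ and $\e(\phi(\xi))$ are algebraically dependent over $\Qb$. The next proposition is proved in Section \ref{sec:pp2}.

\begin{proposition} \label{prop:rat}
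Let $\phi_1,\dots,\phi_l$ be admissible, and assume that the set
\[
G=\{\xi\in J\mid\phi_j(\xi)\in\cD(\gamma_j)\text{ for }j=1,\dots,l\}
\]
has positive measure. Then for every sufficiently large prime $q$, the set $G$ has a Lebesgue density point of the form $p/q$, with $q\nmid p$, in the interior of $J$.
\end{proposition}

\noindent{\it Proof of Proposition \ref{prop:crit}}.
Let $J_0\subset I$ be any compact interval of positive length. We construct compact intervals $J_0\supset J_1\supset\cdots$, finite sets $\mathcal P_0\subset\mathcal P_1\subset\cdots$ of elliptic branches, each branch with a constant $\gamma\in(0,1]$ chosen once and for all, and further elliptic branches $(w^{(l)},\theta^{(l)})$, with the following properties.
\begin{enumerate}
\item[(a)] The branch $w^{(l)}$ and the members of $\mathcal P_l$ are defined on a neighborhood of $J_l$.
\item[(b)] The set $G_l$ of $s\in J_l$ such that $\theta(s)\in\cD(\gamma)$ for all $(w,\theta,\gamma)\in\mathcal P_l$ has positive measure.
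\item[(c)] For every $(w,\theta,\gamma)\in\mathcal P_l$, the function $\theta^{(l)}$ is not an affine function of $\theta$.
\end{enumerate}
We start with $\mathcal P_0=\emptyset$ and $w^{(0)}=w_1$.

Given the data at stage $l$, take $\xi=\theta^{(l)}(s)$ as a coordinate on $J_l$. By (c) and Lemma \ref{lem:alg}, the functions $\theta$ of the members of $\mathcal P_l$ are admissible functions of $\xi$. For a large prime $q$, Proposition \ref{prop:rat} gives a density point $s_0$ of $G_l$, interior to $J_l$, with $\theta^{(l)}(s_0)=p/q$ in lowest terms. Let $w^{(l+1)}$ be the branch born from $w^{(l)}$ at $s_0$ according to Lemma \ref{lem:bif}. Let $\mathcal P_{l+1}$ be obtained from $\mathcal P_l$ by adding $w^{(l)}$ and, if $l=0$, also $w_2,\dots,w_k$. By Lemma \ref{lem:aff}, condition (c) holds at stage $l+1$ provided $q$ is large enough.

Since $s_0$ is a density point, $G_l$ meets the domain of $w^{(l+1)}$ in a set of positive measure, however short that domain is. Choose a compact interval $J_{l+1}\subset J_l$ inside this domain such that $G_l\cap J_{l+1}$ has positive measure. The new members of $\mathcal P_{l+1}$ remove from it a set of measure $O(\gamma)$, so (b) holds if their constants $\gamma$ are small. This completes the induction.

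The nonempty compact sets $\overline{G_l}$ are nested. Let $s\in J_0$ be a common point. Then $\theta(s)\in\overline{\cD(\gamma)}$ for every member of $\bigcup_l\mathcal P_l$. By Lemma \ref{lem:siegel}, the points $w_1(s),\dots,w_k(s)$ and all the $w^{(l)}(s)$ are Siegel centers. The periods of the $w^{(l)}(s)$ are strictly increasing. As $J_0$ was arbitrary, the proposition follows. \fin

\section{Proof of Proposition \ref{prop:rat}} \label{sec:pp2}
We have to verify the inequalities (\ref{eqn:D}) at $\phi_j(p/q)$. Elementary counting does this when $|a|+|b|\le q^{1/4}$, and Theorem \ref{thm:BW} does it when $|a|+|b|>q^{14}$. The two lemmas below deal with the range in between.

\begin{lemma} \label{lem:nonrat}
An admissible function $\phi$ is not a rational function.
\end{lemma}
\pf Let $\Phi(\e(\xi),\e(\phi(\xi)))=0$ be a nontrivial polynomial relation, and let $\Phi_0(z_1)$ be the leading coefficient of $\Phi(z_1,z_2)$ with respect to $z_2$. If $\phi$ is rational, the relation holds for all complex $\xi$ other than the poles of $\phi$. The function $\Phi_0(\e(\xi))\,\e(\phi(\xi))$ is integral over the ring $\C[\e(\xi)]$, so its modulus is at most $C\exp(C|\xi|)$ for some $C$. This excludes finite poles of $\phi$, which would be essential singularities. It also excludes polynomials of degree at least $2$. So $\phi$ is affine, a contradiction. \fin

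\begin{lemma} \label{lem:mid}
Let $\phi$ be admissible. Call $p/q\in J$ {\rm bad} if there are integers $a\ne0$, $b$, $c$ with
\[
|a|+|b|\le q^{14},\qquad |a\phi(p/q)+b\alpha+c|\le\exp(-q^{1/8}).
\]
Then the number of bad points with denominator $q$ is $o(q)$ as $q\to\infty$.
\end{lemma}
\pf Fix an integer $\tilde m>45(\kappa+1)$, with $\kappa$ as in (\ref{eqn:alpha}). Put $n=18\tilde m$, and fix an integer $K\ge n$. Divide the points $p/q\in J$ into blocks of $K$ consecutive points. We shall show that all but $o(q)$ of the blocks contain fewer than $2n$ bad points. Since $n$ does not depend on $K$, the lemma then follows by letting $K\to\infty$.

Consider a block starting at $\xi_0$, and put $\phi_q(u)=\phi(\xi_0+u/q)$ for $0\le u\le K$. The estimates below are uniform in $u$ and $\xi_0$. Their constants may depend on $K$, and $q$ is assumed to be large.

{\it Step 1.} For each fixed $m\ge1$ there are polynomials $A,B,C\in\Z[u]$ of degree less than $9m$, with $C\ne0$, such that on $[0,K]$
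\begin{equation} \label{eqn:ABC}
C=O(q^{3m}),\qquad A-C\phi_q=O(q^{-m}),\qquad B-C\alpha=O(q^{-m}).
\end{equation}
Indeed, let $Q$ be the Taylor polynomial of $\phi_q$ at $0$ of degree less than $4m$, so that $\phi_q-Q=O(q^{-4m})$. There are more than $q^{15m^2}$ polynomials $C$ of degree less than $5m$ with integer coefficients in $[0,q^{3m}]$. The polynomials $CQ$ and $C\alpha$ together have at most $14m$ coefficients, and $(\R/\Z)^{14m}$ is covered by $q^{14m^2}$ boxes of side $q^{-m}$. By the pigeonhole principle, there is a nonzero $C$ with coefficients of modulus at most $q^{3m}$ such that all coefficients of $CQ$ and $C\alpha$ are within $q^{-m}$ of integers. Rounding them gives $A$ and $B$.

{\it Step 2.} Let $(A,B,C)$ and $(\tilde A,\tilde B,\tilde C)$ be given by Step 1 for $m=15$ and $m=\tilde m$ respectively. Then the polynomial $V=B\tilde C-\tilde BC\in\Z[u]$ is nonzero. To see this, take an integer $u\in[0,K]$ at which $C\tilde C$ does not vanish. At this point, (\ref{eqn:alpha}) and (\ref{eqn:ABC}) give
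\[
|V|\ge|\tilde C|\,|B-C\alpha|-|C|\,|\tilde B-\tilde C\alpha|\ge c'q^{-45\kappa}-O(q^{45-\tilde m})>0
\]
for some constant $c'>0$. Define $U\in\R[u]$ by
\[
\mathrm{Det}\begin{pmatrix}A&B&C\\ \tilde A&\tilde B&\tilde C\\ \phi_q&\alpha&1\end{pmatrix}=V\phi_q+U .
\]
Both $U$ and $V$ have degree less than $n$.

Suppose that $\xi_0+u/q$ is a bad point of the block, and put $\Lambda=a\phi_q(u)+b\alpha+c$. At this $u$, the integer
\[
aA+bB+cC=C\Lambda+a(A-C\phi_q)+b(B-C\alpha)
\]
is $O(q^{-1})$, and hence zero. In the same way $a\tilde A+b\tilde B+c\tilde C=0$. So the matrix above sends $(a,b,c)$ to $(0,0,\Lambda)$, and Cramer's rule gives $a(V\phi_q+U)=\Lambda V$. As $V$ is bounded by a fixed power of $q$, we obtain
\begin{equation} \label{eqn:tiny}
V(u)\phi_q(u)+U(u)=O(q^{-M})\qquad\text{for every }M .
\end{equation}

{\it Step 3.} Suppose that the block contains $2n$ bad points $\xi_i=\xi_0+u_i/q$, $1\le i\le 2n$. Let $\mathcal M$ be the $2n\times2n$ matrix whose $i$-th row is $(u_i^j,\ u_i^j\phi_q(u_i))_{0\le j<n}$. Its entries are bounded. The coefficient vector of $(U,V)$ has norm at least $1$, since $V$ is a nonzero integer polynomial. By (\ref{eqn:tiny}), $\mathcal M$ sends it to a vector of norm $O(q^{-M})$. Therefore $\mathrm{Det}\,\mathcal M=O(q^{-M})$ for every $M$.

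On the other hand, let $\mathcal W$ be the Wronskian of the $2n$ functions $\xi^j$, $\xi^j\phi(\xi)$, $0\le j<n$. Column operations, followed by taking divided differences of the rows, give
\[
\mathrm{Det}\,\mathcal M=q^{n(n-1)}\,\mathrm{Det}\bigl(\xi_i^j,\ \xi_i^j\phi(\xi_i)\bigr)
=q^{n(n-1)}\prod_{i<i'}(\xi_{i'}-\xi_i)\cdot\Bigl\{\frac{\mathcal W(\xi_0)}{\prod_{j<2n}j!}+O(q^{-1})\Bigr\}.
\]
Since $|\xi_{i'}-\xi_i|\ge1/q$, it follows that $\mathcal W(\xi_0)=O(q^{-1})$. By Lemma \ref{lem:nonrat} the $2n$ analytic functions are linearly independent, so $\mathcal W$ has finitely many zeros in $J$. Hence $\xi_0$ is at distance $o(1)$ from one of these zeros. Only $o(q)$ blocks have this property. \fin

\noindent{\it Proof of Proposition \ref{prop:rat}}.
For integers $a\ne0$ and $b$, write $h=|a|+|b|$ and
\[
Z_{j,a,b}=\bigl\{\xi\in J\bigm|\|a\phi_j(\xi)+b\alpha\|\le\gamma_j\exp(-\sqrt h)\bigr\}.
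\]
Then $G$ is the complement in $J$ of the union of these closed sets. As $\phi_j'$ does not vanish, $Z_{j,a,b}$ is a union of $O(h)$ intervals of total length $O(\exp(-\sqrt h))$. For each $h$ there are $O(h)$ such sets.

The sets with $h\le q^{1/4}$ make up $O(q^{3/4})$ intervals, and their complement in $J$ contains $G$. So this complement contains at least $q|G|-O(q^{3/4})$ points $p/q$, where $|G|>0$ is the measure of $G$. A point $p/q$ lying in some $Z_{j,a,b}$ with $q^{1/4}<h\le q^{14}$ is bad for $\phi_j$, and by Lemma \ref{lem:mid} there are only $o(q)$ such points. Thus, for every large prime $q$, there is a point $\xi_0=p/q$ interior to $J$, with $q\nmid p$, which lies in no $Z_{j,a,b}$ with $h\le q^{14}$.

Let $\Phi_j$ be an irreducible polynomial over $\Qb$ with $\Phi_j(\e(\xi),\e(\phi_j(\xi)))=0$. The curve $\Phi_j=0$ is not of the form $z_1^mz_2^n=c$, since $\phi_j$ is not affine. Put $\zeta=\e(\xi_0)$ and $\mu_j=\e(\phi_j(\xi_0))$. If $a\phi_j(\xi_0)+b\alpha$ were an integer for some $a\ne0$, then a positive power of $(\zeta,\mu_j)$ would lie in $\{1\}\times\delta^{\Z}$. By Theorem \ref{thm:L}, the curve has only finitely many such points. Since $\zeta$ has order $q$, this cannot happen for large $q$.

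The number $\mu_j$ is a root of the nonzero polynomial $\Phi_j(\zeta,\cdot)$, and $\zeta$ is a root of unity. So $\mu_j$ has degree $O(q)$, and its height is bounded independently of $p$ and $q$. Theorem \ref{thm:BW} now gives a constant $C$, independent of $p$ and $q$, such that
\begin{equation} \label{eqn:baker}
\|a\phi_j(\xi_0)+b\alpha\|\ge(2+h)^{-Cq^6}\qquad\text{whenever } a\ne0 .
\end{equation}
For $h>q^{14}$ and $q$ large, we have $Cq^6\log(2+h)\le Ch^{3/7}\log(2+h)<\sqrt h$. So $\xi_0$ lies in no $Z_{j,a,b}$ with $h>q^{14}$ either, and therefore $\xi_0\in G$.

It remains to show that $\xi_0$ is a density point, with $q$ now fixed. If $Z_{j,a,b}$ meets $[\xi_0-\epsilon,\xi_0+\epsilon]$, then (\ref{eqn:baker}) gives
\[
(2+h)^{-Cq^6}\le\exp(-\sqrt h)+O(h\epsilon).
\]
Each $Z_{j,a,b}$ is closed and does not contain $\xi_0$, so $h$ must be large when $\epsilon$ is small. The inequality then forces $h\ge\epsilon^{-c}$ for some constant $c>0$. Hence the measure of $[\xi_0-\epsilon,\xi_0+\epsilon]\setminus G$ is at most
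\[
\sum_{h\ge\epsilon^{-c}}O\bigl(h\exp(-\sqrt h)\bigr)=o(\epsilon).
\]
This proves the proposition. \fin

\end{document}
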